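\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\A{\mathbb{A}}
\def\F{\mathbb{F}}
\def\W{\mathbb{W}}
\def\GL{\mathrm{GL}}
\def\PGL{\mathrm{PGL}}
\def\SL{\mathrm{SL}}
\def\Sp{\mathrm{Sp}}
\def\OO{\mathrm{O}}
\def\SO{\mathrm{SO}}
\def\Sym{\mathrm{Sym}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\Res{\operatorname*{Res}}
\def\cW{\mathcal{W}}
\def\cM{\mathcal{M}}
\def\cE{\mathcal{E}}
\def\cH{\mathcal{H}}
\def\cF{\mathcal{F}}
\def\cL{\mathcal{L}}
\def\cS{\mathcal{S}}
\def\bm{\mathbf{m}}
\def\na{\mathsf{a}}
\def\nb{\mathsf{b}}
\def\bsl{\backslash}
\def\ep{\epsilon}

\title[The cubic moment in half-integral weight]{The cubic moment of Fourier coefficients\\ of half-integral weight}
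\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an asymptotic formula for the cubic moment of the Fourier coefficients of cusp forms of half-integral weight. For any three forms orthogonal to the unary theta series, holomorphic or not and of any level, a smooth sum of $c_1(n)c_2(n)c_3(n)$ of length $X$ equals $CX^{3/4}+O(X^{5/8+\ep})$. Two further results concern the constant. First, we give a criterion for its non-vanishing in terms of the central value and the local root numbers of an $L$-function of degree $14$. Second, we compute it in closed form for theta series of spherical harmonics, and so obtain the third moment of the Weyl sums in Linnik's problem on sums of three squares.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Up to elementary factors, the Shintani double zeta functions are Mellin transforms of Eisenstein series of half-integral weight. Kim, Tsuzuki and Wakatsuki \cite{KTW} studied them by means of an adelic zeta integral, and deduced an asymptotic formula for the first moment of the Fourier coefficients of these Eisenstein series (see also \cite{GH}). The coefficient at a fundamental discriminant $d$ is $L(1/2,\chi_d)$, and multiple Dirichlet series also give access to its second and third moments. The third moment has a secondary term of size $X^{3/4}$. It was conjectured in \cite{DGH}, found conditionally by Zhang \cite{Zh}, and established by Diaconu and Whitehead \cite{DW}.

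For a cuspidal eigenform, the coefficient $c(d)$ is a square root of a central $L$-value \cite{Wa}, and its sign is not given by any $L$-function. The first two moments are covered by the methods of Hecke and Rankin--Selberg. The fourth moment forgets the sign and is a moment of $L$-values; see Li \cite{Li}. The third moment depends on the sign. The only estimate for it that we know in the literature is the bound $X^{1+\ep}$, obtained by taking absolute values. The purpose of this paper is to evaluate it asymptotically.

Let $g$ be a cusp form of weight $k\in\frac12+\Z$ on $\Gamma_0(4M)$, whose multiplier system is that of Jacobi's theta function times a Dirichlet character $\chi_g$. We normalize its coefficients by
\[
g(z)=\sum_{n\geq1}c(n)n^{\frac{k-1}2}e^{2\pi inz}\quad\text{or}\quad
g(x+iy)=\sum_{n\neq0}\frac{c(n)}{|n|^{1/2}}W_{\frac k2\mathrm{sgn}(n),ir}(4\pi|n|y)e^{2\pi inx},
\]
according as $g$ is holomorphic or a Maass form. Thus $c(n)$ is of size $1$ in mean square. We always assume that $g$ is orthogonal to the automorphic representations generated by unary theta series. This is automatic for holomorphic forms of weight at least $5/2$. For $\Psi\in C_c^\infty(\R_{>0})$ put $\tilde\Psi(w)=\int_0^\infty\Psi(y)y^{w-1}dy$.

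\begin{thm}\label{thm:main}
Let $g_1,g_2,g_3$ be such forms, with coefficients $c_i(n)$. The series
\[
D_\pm(w):=\sum_{n=1}^\infty c_1(\pm n)c_2(\pm n)c_3(\pm n)\,n^{-w}
\]
continue meromorphically to $\Re(w)>5/8$, with polynomial growth in vertical strips. They are holomorphic there except for at most a simple pole at $w=3/4$, with residue $C_\pm$, say. Consequently
\[
\sum_{n=1}^\infty c_1(\pm n)c_2(\pm n)c_3(\pm n)\,\Psi(n/X)=C_\pm\tilde\Psi(3/4)X^{3/4}+O(X^{5/8+\ep}).
\]
\end{thm}

For a non-zero holomorphic form we have $\sum|c(n)|^3\Psi(n/X)\gg X$ if $0\neq\Psi\geq0$, by H\"older's inequality. So if the $c(n)$ are real, the positive ones carry the proportion $\frac12+O(X^{-1/4})$ of this sum. This is the equidistribution of signs suggested by Bruinier and Kohnen \cite{BK}, for the weight $|c(n)|^3$. The term $X^{3/4}$ is a bias, and the next theorem tells when it occurs.

For cuspidal representations $\pi_1,\pi_2,\pi_3$ of $\PGL_2(\A)$, put formally
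\[
\Pi:=(\pi_1\times\pi_2\times\pi_3)\boxplus\pi_1\boxplus\pi_2\boxplus\pi_3 .
\]
That is, the $L$- and $\varepsilon$-factors of $\Pi$ are the products of those of the four summands. We say that $(g_1,g_2,g_3)$ has \emph{type} $(\pi_1,\pi_2,\pi_3;\chi)$ if each $g_i$ generates an irreducible representation with Shimura lift $\pi_i$ (normalized in \S\ref{sec:cusp}) and $\chi_{g_1}\chi_{g_2}\chi_{g_3}=\chi$.

\begin{thm}\label{thm:crit}
The following conditions are equivalent.
\begin{itemize}
\item[(a)] Some triple of type $(\pi_1,\pi_2,\pi_3;\chi)$ has $C_+\neq0$ or $C_-\neq0$.
\item[(b)] $\chi^2=1$, $L(\frac12,\Pi\otimes\chi)\neq0$, and $\varepsilon_v(\frac12,\Pi\otimes\chi)=1$ at every place $v$.
\end{itemize}
\end{thm}

Diaconu and Whitehead drew attention to an unexplained factor $\zeta(1/2)^7$ in their secondary term. In their case the $\pi_i$ are Eisenstein, and $\zeta(1/2)^7$ is a square root of $L(\frac12,\Pi)=\zeta(1/2)^{14}$.

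We compute the constant completely in one classical case. Let $Y$ be a homogeneous harmonic polynomial of positive degree on $\R^3$, and put
\[
r(n,Y):=\sum_{y\in\Z^3,\ |y|^2=n}Y(y/|y|).
\]
By linearity, it is enough to consider $Y$ which are invariant under $\OO_3(\Z)$ and are eigenfunctions of the Hecke operators at odd primes. Such a $Y$ corresponds to a newform of level $2$ and weight $2\deg Y+2$. Let $\lambda_Y(p)\in[-2,2]$ be its normalized eigenvalues, and let $L^{(2)}(s,Y)$ be the continuation of $\prod_{p>2}(1-\lambda_Y(p)p^{-s}+p^{-2s})^{-1}$.

\begin{thm}\label{thm:sphere}
For three such eigenfunctions,
\[
\sum_{n=1}^\infty\Psi\Big(\frac nX\Big)\prod_{i=1}^3r(n,Y_i)=\mathcal K\int_{\R^3}(Y_1Y_2Y_3)\Big(\frac y{|y|}\Big)\Psi\Big(\frac{|y|^2}X\Big)dy+O(X^{11/8+\ep}),
\]
where
\[
\mathcal K=288\prod_{i=1}^3L^{(2)}(\tfrac12,Y_i)\prod_{p>2}\Big\{\Big(1-\frac1{p^2}\Big)\Big(1-\frac1{p^3}\Big)-\Big(1-\frac1p\Big)^2\sum_{i=1}^3\frac{\lambda_{Y_i}(p)}{p^{3/2}}\Big\}.
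\]
\end{thm}

The main term is a multiple of $X^{3/2}$. It is the contribution of the triples of equal lattice points, times an arithmetic factor. So Theorem \ref{thm:sphere} is a third-order counterpart of the variance formula of Luo, Rudnick and Sarnak \cite{LRS}. For example, $Y=y_1^4+y_2^4+y_3^4-\frac35|y|^4$ is an eigenfunction, and $Y^3$ has mean $384/125125$ on the sphere. Since $r(1,Y)\neq0$, formula \eqref{eq:rallis} below gives $L^{(2)}(\frac12,Y)>0$. Hence the cubic moment of $r(n,Y)$ has a positive main term.

We start from Garrett's triple product integral \cite{Ga,PSR}, taken on the metaplectic cover of $\Sp_6$, and we treat its residue by the see-saw argument of Harris and Kudla \cite{HK}. These two steps are adaptations of known methods. Getz and Liu \cite{GL} used Garrett's integral to study triples of quadratic spaces of even dimension. Katsurada and Kim \cite{KK} obtained a triple convolution of two cusp forms and a Cohen Eisenstein series from the Rankin--Selberg series of Ikeda lifts.

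The integral does not represent $D_\pm(w)$. It represents a series modified at every prime, and the modification depends on quadratic symbols. The main point of the paper is to remove it without losing the pole. Diaconu and Whitehead solved the corresponding problem by a sieve and a recursion based on functional equations in four variables, which cusp forms do not have. We use harmonic analysis on the Lagrangian Grassmannian over $\F_p$ instead. Modulo Hecke operators, the modification lies in a single representation of $\Sp_6(\F_p)$ (Theorem \ref{thm:local}). The intertwining operator acts on this representation by a scalar which grows slowly enough for the sieve to converge, and which vanishes at the pole.

We treat only smooth sums over all integers $n$; we make no claim about sharp cutoffs or about sums over fundamental discriminants.

Section \ref{sec:prelim} collects the known results that we use. Section \ref{sec:local} contains the local computations. Theorems \ref{thm:main} and \ref{thm:crit} are proved in Section \ref{sec:global}, and Theorem \ref{thm:sphere} in Section \ref{sec:appl}.

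\section{Preliminaries}\label{sec:prelim}

\subsection{Notations}
Let $\A$ be the adele ring of $\Q$, and $\psi$ the character of $\A/\Q$ with $\psi_\infty(x)=e^{2\pi ix}$. For an algebraic group $H$ put $[H]=H(\Q)\bsl H(\A)$. Dirichlet characters are regarded as characters of $\A^\times/\Q^\times\R_{>0}$, and $\chi_a$ is the character attached to $\Q(\sqrt a)$.

The letter $S$ denotes a finite set of places containing $2$ and $\infty$. We put $\Q_S=\prod_{v\in S}\Q_v$ and $|\cdot|_S=\prod_{v\in S}|\cdot|_v$. For each class $\delta\in\Q_S^\times/(\Q_S^\times)^2$ we fix $a_\delta\in\delta$ with $|a_\delta|_S=1$.

On $\Q_v$ we use the self-dual measure. On $\Q_v^\times$ and $\SL_2(\Q_v)$ with $v\in S$ we use the measures given by gauge forms over $\Z$. For $p\notin S$ we give $\Z_p^\times$ and $\SL_2(\Z_p)$ volume $1$. Right translation is written $\rho$.

\subsection{Metaplectic groups}
Let $\W=\W_1\oplus\W_2\oplus\W_3$, where $\W_i$ is a plane with symplectic basis $e_i,e_i^*$. Put $G=\Sp(\W)$ and $H=\SL_2^3\subset G$. Let $\tilde G$ be the metaplectic extension of $G(\A)$ by the circle group, and $\omega$ its Weil representation on $\cS(\A^3)$. We use the same notation locally. A function on $\tilde G$ is \emph{genuine} if the circle acts on it as in $\omega$, and \emph{anti-genuine} if its conjugate is genuine. The group $G(\Q)$ lifts canonically. For odd $p$ we lift $K_p=G(\Z_p)$ so that it fixes the characteristic function $\varphi^0$ of $\Z_p^3$. In each factor $\SL_2$ we lift $n(b)=\left(\begin{smallmatrix}1&b\\0&1\end{smallmatrix}\right)$ and $m(t)=\mathrm{diag}(t,t^{-1})$ by
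\[
\omega(n(b))\varphi(y)=\psi(by^2)\varphi(y),\qquad\omega(m(t))\varphi(y)=|t|^{1/2}\varphi(ty).
\]
Put $\bm(t)=(m(t),m(t),m(t))$ and
\[
N_0=\{(n(b_1),n(b_2),n(b_3))\mid b_1+b_2+b_3=0\},\qquad H_0=\bm(\GL_1)N_0 .
\]
Let $P$ be the stabilizer of the Lagrangian
\[
L_0=\langle e_1-e_2,\ e_2-e_3,\ e_1^*+e_2^*+e_3^*\rangle,
\]
and put $\nu(q)=\det(q|L_0)$ for $q\in P$. The functional $J(\varphi)=\int\varphi(y,y,y)\,dy$ spans the functionals invariant under $L_0$ in the Heisenberg group. We lift $P$ so that $J(\omega(q)\varphi)=|\nu(q)|^{1/2}J(\varphi)$. This agrees with the lifts above on $H_0$ and on $P(\Q)$, and $\nu(\bm(t))=t$.

\subsection{Cusp forms of half-integral weight}\label{sec:cusp}
Let $\sigma$ be an irreducible genuine cuspidal representation of the metaplectic $\SL_2$, orthogonal to the unary theta series and unramified outside $S$. Its Shimura lift $\pi$ is a cuspidal representation of $\PGL_2(\A)$. We normalize $\pi$ so that, for $p\notin S$, the operator $\int_{\SL_2(\Z_p)}\sigma(km(p))\,dk$ acts on the spherical vector by $\lambda(p)/(p+1)$, where $\lambda(p)$ is the normalized Hecke eigenvalue of $\pi$. We regard $\sigma_S$ as a subspace of $\sigma$ by fixing a spherical vector outside $S$.

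For each $\delta$ there is at most one Whittaker model $\phi\mapsto\cW_{\phi,\delta}$ of $\sigma_S$ for the character $n(b)\mapsto\psi(a_\delta b)$. Classes $\delta$ without a model are omitted from all sums. We need the following facts.

\smallskip\noindent
{\bf (W1)} (\cite{Wa}, and the bound $7/64$ of \cite{KS}.) For $\phi$ finite under the maximal compact subgroup, the local Whittaker functions satisfy $\cW(m(t)k)\ll_A|t|^{7/8}(1+|t|)^{-A}$. Let $p\notin S$ and let $a$ be a squarefree integer. The spherical Whittaker function for $\psi(ab)$ can be normalized by $\cW(1)=1$. If $\cW(m(p^j))=p^{-j}u(j)$, then $u(j)=0$ for $j<0$ and
\[
\sum_{j\geq0}u(j)y^j=\frac{1-(\frac ap)p^{-1/2}y}{1-\lambda(p)y+y^2}.
\]
In particular $u(j)\ll p^{j/8}$ with an absolute constant.

\smallskip\noindent
{\bf (W2)} (\cite{Wa,BM}.) Let $a=a_\delta t^2$ be squarefree, $t\in\Q_S^\times$. The $a$-th Fourier coefficient of $\phi\in\sigma_S$ at the identity is $A_\sigma(a)|a|_S^{-1/2}\cW_{\phi,\delta}(m(t))$, where $A_\sigma(a)$ is independent of $\phi$ and
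\[
|A_\sigma(a)|^2\ll|a|^\ep\,|L(\tfrac12,\pi\otimes\chi_a)|.
\]
The quadratic large sieve \cite{HB} bounds the second moment of these $L$-values. Hence $\sum_{|a|\leq X}|A_\sigma(a)|^4\ll X^{1+\ep}$.

\smallskip\noindent
{\bf (W3)} (\cite{Wa}, \cite[Theorem 1.4]{GS}.) Let $V$ be a ternary quadratic space. Then $\SO(V)=PB^\times$ for a quaternion algebra $B$, with local invariants $\varepsilon(B_v)=\pm1$. Let $\chi_V$ be the quadratic character such that $m(t)$ acts on $\cS(V(\A))$ by $\varphi(y)\mapsto\chi_V(t)|t|^{3/2}\varphi(ty)$.

The theta lift of $\sigma$ to $\OO(V)=\SO(V)\times\{\pm1\}$ is non-zero for at most one $V$ with given $\chi_V$. If it is non-zero, then its restriction to $\SO(V)$ is the Jacquet--Langlands transfer $\tau$ of $\pi\otimes\chi_V$, and $-1\in\OO(V_v)$ acts by $\varepsilon(B_v)\varepsilon_v(\frac12,\pi\otimes\chi_V)$. An infinite-dimensional cuspidal representation $\tau$ of $\SO(V)$ arises in this way from some $\sigma$ if and only if $L(\frac12,\tau)\neq0$.

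\smallskip\noindent
{\bf (W4)} (\cite{HK,Pr,Lo}.) We have $L(\frac12,\pi_1\times\pi_2\times\pi_3)\neq0$ if and only if, for some $B$, the integral over $[PB^\times]$ is non-zero on the product of the Jacquet--Langlands transfers. In that case $\varepsilon(B_v)=\varepsilon_v(\frac12,\pi_1\times\pi_2\times\pi_3)$ for all $v$.

\subsection{Siegel Eisenstein series}
Let $I(s,\chi)$ be the space of smooth anti-genuine functions on $\tilde G$ with
\[
f(qg)=\chi(\nu(q))|\nu(q)|^{s+2}f(g)\qquad(q\in P(\A)).
\]
A section $f_s$ is \emph{standard} if its restriction to the maximal compact subgroup $\tilde K$ is $\tilde K$-finite and independent of $s$. Put $E(g,f_s)=\sum_{\gamma\in P(\Q)\bsl G(\Q)}f_s(\gamma g)$ for $\Re(s)>2$. At an odd prime where $\chi$ is unramified, let $f^0_s$ be the spherical section with $f_s^0(1)=1$, and put
\[
\na_p(s,\chi)=L_p(2s,\chi^2)L_p(2s-2,\chi^2),\qquad\nb_p(s,\chi)=L_p(2s+1,\chi^2)L_p(2s+3,\chi^2).
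\]
The products over $p\notin S$ are written $\na^S$ and $\nb^S$.

\smallskip\noindent
{\bf (E1)} (\cite{MW,Sh}.) For standard $f_s$, the series $E(g,f_s)$ continues meromorphically to $\C$ with moderate growth in $g$. It satisfies $E(g,f_s)=E(g,M(s)f_s)$, where $M(s)=\otimes_vM_v(s)$ is the intertwining operator to $I(-s,\bar\chi)$. We have $M_p(s)f_s^0=(\na_p/\nb_p)(s,\chi)f^0_{-s}$.

\smallskip\noindent
{\bf (E2)} (The regularized Siegel--Weil formula \cite{KR}, in the metaplectic case \cite{Ik,Ic}; see \cite[\S\S5--8]{GQT}.) In $\Re(s)\geq0$ the poles of $E(g,f_s)$ are simple and lie in $\{\frac12,\frac32\}$. They occur only if $\chi^2=1$.

The space of residues at $s=\frac12$ is $\bigoplus_V\overline{\Theta(V)}$, where $V$ runs over the ternary spaces with $\chi_V=\chi$. Here $\Theta(V)$ consists of the regularized theta integrals
\[
\Theta(g,\varphi)=\int_{[\OO(V)]}\theta(g,r;\mathfrak z\varphi)\,dr,\qquad\varphi\in\cS(V(\A)^3)\ \text{$\tilde K$-finite}.
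\]
The symbol $\mathfrak z$ denotes a Hecke operator of $\OO(V)$ which fixes the constants and makes the integrand rapidly decreasing; $\mathfrak z=1$ if $V$ is anisotropic. Moreover $\Theta(V)\cong\otimes_vR(V_v)$, where $R(V_v)$ is the irreducible representation on the functions
\[
f_\varphi(g)=\int_{V_v}(\omega_V(g)\varphi)(y,y,y)\,dy .
\]
Its complex conjugate is contained in $I_v(-\frac12,\chi)$.

\smallskip
We also need a weak bound in the variable $s$. Call an entire function on $\C^n$ \emph{tame} if it is bounded on every set on which the real part of the variable is bounded.

\begin{lem}\label{lem:tame}
Let $f_s$ be standard, and let $\phi$ be a genuine cusp form on the preimage of $H(\A)$. Then $\int_{[H]}E(h,f_s)\phi(h)\,dh$ is a quotient of two tame functions.
\end{lem}

\begin{proof}
This is the usual convexity argument (cf.\ \cite[\S4]{DGH}). Let $\Phi_z$, $z\in\C^3$, be a standard section induced from a Borel subgroup of $P$. Put $Z(z)=\int_{[H]}E(h,\Phi_z)\phi(h)\,dh$.

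Consider first $\SL_2$ and its cover, with finitely many characters and $\tilde K$-types. The classical Fourier expansions give a tame function $\Delta\not\equiv0$ of one variable $z'$ with the following properties. Its product with the intertwining matrix is tame. Its product with the Eisenstein series is entire, and is $O(y^{|\Re z'|+2})$ on Siegel sets, uniformly in vertical strips.

Let $c$ be large. For a simple root $\alpha$, let $\Omega_\alpha$ be the tube on which $\Re\langle z,\beta^\vee\rangle>c$ for all positive roots $\beta\neq\alpha$. By induction in stages, $\Delta(\langle z,\alpha^\vee\rangle)Z(z)$ is holomorphic on $\Omega_\alpha$, and bounded when $\Re z$ stays in a compact set. By the functional equations, the product of $Z(z)$ with a suitable power of $\prod_\beta\Delta(\langle z,\beta^\vee\rangle)$, taken over all roots, has the same properties on the union of the Weyl translates of the $\Omega_\alpha$. This union is a connected tube with convex hull $\C^3$. By Bochner's theorem the product is entire. It is tame, because extension to the convex hull of a tube introduces no new values.

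Now take $\Phi_z=f_s$ on $\tilde K$. The spherical Eisenstein series of $\GL_3$ has a non-zero constant as an iterated residue. So the integral in the lemma is a constant multiple of an iterated residue of $Z(z)$ along a line. This residue is a rational expression in derivatives of tame functions, and these derivatives are tame by Cauchy's formula.
\end{proof}

\section{Local zeta integrals}\label{sec:local}

Fix $\sigma_1,\sigma_2,\sigma_3$ as in \S\ref{sec:cusp}, with Shimura lifts $\pi_i$ and eigenvalues $\lambda_i(p)$. From now on $\sigma=\sigma_1\otimes\sigma_2\otimes\sigma_3$, and $\cW_{\phi,\delta}$ is the tensor product of the three models. Fix $\chi$, unramified outside $S$, such that
\begin{equation}\label{eq:central}
\text{$\bm(-1)$ acts on $\sigma_v$ by $\chi_v(-1)$ for every $v$.}
\end{equation}

\subsection{Orbits, and the places in $S$}

\begin{lem}\label{lem:orbit}
Over any field, the Lagrangians $L$ with $L\cap\W_i=0$ for all $i$ form the $H$-orbit of $L_0$. The stabilizer of $L_0$ is $H_0$.
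\end{lem}

\begin{proof}
For such an $L$, each $L\cap(\W_i\oplus\W_j)$ is a line. Since $L$ is isotropic, the two lines involving $\W_i$ project to the same line of $\W_i$, which we may move to $\langle e_i\rangle$. After rescaling the $e_i$, the space $L$ contains $e_1-e_2$ and $e_2-e_3$. It then contains $e_1^*+e_2^*+e_3^*+be_1$ for some $b$, and $n(-b)$ in the first factor moves it to $L_0$. The same steps give the stabilizer.
\end{proof}

For $\tilde K$-finite $\phi\in\sigma_S$ and its translates, and $f\in I_S(s,\chi)$, put
\begin{align*}
\cM_\delta(s,\phi)&=\int_{\Q_S^\times}\cW_{\phi,\delta}(\bm(t))\chi(t)|t|_S^{s-2}d^\times t,\\
Z_\delta(s,f,\phi)&=\int_{(N_0\bsl H)(\Q_S)}f(h)\cW_{\phi,\delta}(h)\,dh=\int_{(H_0\bsl H)(\Q_S)}f(h)\cM_\delta(s,\sigma(h)\phi)\,dh .
\end{align*}

\begin{lem}\label{lem:bad}
{\rm(i)} These integrals converge absolutely for $\Re(s)\geq-\frac12$. We have $Z_\delta(s,f,\phi)\ll_\phi\sup_{\tilde K}|f|$, uniformly in vertical strips.

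{\rm(ii)} For each $\delta_0$ there are a $\tilde K$-finite $\phi$ and an entire family $f_s\in I_S(s,\chi)$ such that $Z_\delta(s,f_s,\phi)$ is $1$ for $\delta=\delta_0$ and $0$ otherwise. The family has fixed level, and its derivatives along $\tilde K$ have polynomial growth in vertical strips.

{\rm(iii)} Given $s_0$ with $\Re(s_0)>-\frac12$, there are standard sections $f^{\delta'}_s$ and $\tilde K$-finite vectors $\phi^{\delta'}$ such that the matrix $(Z_\delta(s_0,f^{\delta'}_{s_0},\phi^{\delta'}))_{\delta,\delta'}$ is invertible.
\end{lem}

\begin{proof}
(i) Work at one place. Write $h=(n(b)m(t_1),m(t_2),m(t_3))k$ and $T=\max|t_i|$. The Pl\"ucker coordinates of $h^{-1}L_0$ show that
\[
f(h)\ll\sup\nolimits_{\tilde K}|f|\cdot\big(|t_1t_2t_3|/\max(|b|,T^2)\big)^{\Re(s)+2}.
\]
The measure is $|t_1t_2t_3|^{-2}db\,d^\times t_1d^\times t_2d^\times t_3\,dk$. Integrate over $b$, and use $T^3\geq|t_1t_2t_3|$ and (W1). We are left with the cube of $\int|t|^{\Re(s)/3+5/24}(1+|t|)^{-A}d^\times t$, which converges. The claim for $\cM_\delta$ is immediate from (W1).

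(ii) Let $\mathcal T$ be the set of $(\bar n_1,m(t_2)\bar n_2,m(t_3)\bar n_3)$ with $\bar n_i$ lower unipotent. The elements $(n(b),1,1)y$, $y\in\mathcal T$, parametrize a Zariski open subset of $P\bsl G$. For $\Psi_1\in C_c^\infty(\mathcal T)$ and $\Psi_2\in C_c^\infty(\delta_0)$ put
\[
f_s((n(b),1,1)y)=\Psi_1(y)\int_{\Q_S}\Psi_2(u)|u|_S^{-s/2}\psi(-ub)\,du .
\]
This is a Schwartz function on the open subset. Its extension by zero is therefore smooth, and it has the stated growth. By Fourier inversion,
\[
Z_\delta(s,f_s,\phi)=\int_{\mathcal T}\int_{\Q_S^\times}\Psi_1(y)\Psi_2(a_\delta t^2)\cW_{\phi,\delta}(\bm(t)y)\chi(t)|t|_S^{-2}d^\times t\,dy .
\]
This is independent of $s$ and vanishes for $\delta\neq\delta_0$. By \eqref{eq:central} the integrand depends only on $t^2$ and $y$. So we can make the integral equal to $1$ for $\delta=\delta_0$.

(iii) Approximate the sections in (ii) by $\tilde K$-finite ones, and use (i).
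\end{proof}

\subsection{The Lagrangian Grassmannian over $\F_p$}
In the rest of this section $p\notin S$. Let $\cL$ be the set of Lagrangians of $\W(\F_p)$. Let $\cF_r$ be the span of the indicator functions $L\mapsto1_{U\subset L}$, with $U$ isotropic of dimension at most $r$. Let $\cH_r$ be the orthogonal complement of $\cF_{r-1}$ in $\cF_r$. The spaces $\cH_0,\dots,\cH_3$ are irreducible and pairwise inequivalent under $G(\F_p)$ \cite{St}.

Put $\eta_i(L)=\dim(L\cap\W_i)\in\{0,1\}$. If two of the $\eta_i(L)$ equal $1$, so does the third. Let $\eta_{\rm cl}=\eta_1\eta_2$ be the indicator function of this event. The indicator function of the orbit of $L_0$ is $\eta_{\rm op}=1-\sum_i\eta_i+2\eta_{\rm cl}$. Define
\[
\eta^*=\eta_{\rm cl}-\frac{\eta_1+\eta_2+\eta_3}{p+1}+\frac2{(p+1)(p^2+1)},
\]
so that
\begin{equation}\label{eq:open}
\eta_{\rm op}=2\eta^*+1-\frac4{(p+1)(p^2+1)}-\frac{p-1}{p+1}(\eta_1+\eta_2+\eta_3).
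\end{equation}

\begin{lem}\label{lem:H2}
We have $\eta^*\in\cH_2$.
\end{lem}

\begin{proof}
Clearly $\eta^*$ lies in $\cF_2$ and is $H(\F_p)$-invariant. So it suffices to show that it is orthogonal to the invariant functions in $\cF_1$. These are spanned by the functions $\#(L\cap\sum_{i\in I}\W_i)$, $I\subset\{1,2,3\}$. Since $\dim(L\cap\W_i^\perp)=1+\eta_i(L)$, they are spanned by $1,\eta_1,\eta_2,\eta_3$. The orthogonality now follows from
\[
\#\cL=(p+1)(p^2+1)(p^3+1),\quad\sum_\cL\eta_i=(p+1)^2(p^2+1),\quad\sum_\cL\eta_{\rm cl}=(p+1)^3.\qedhere
\]
\end{proof}

\subsection{Hecke operators and the intertwining operator}
For $g\in\tilde G_p$, let $L(g)\in\cL$ be the reduction of the lattice $g^{-1}L_0\cap\W(\Z_p)$. For a function $\eta$ on $\cL$, write $\eta f_s^0$ for the section $g\mapsto\eta(L(g))f^0_s(g)$. These are all the vectors fixed by the principal congruence subgroup of level $p$. Put
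\[
x=\chi_p(p)p^{-s-1},\qquad\beta_p(s,\chi)=\chi_p(p)^{-2}p^{2s}/\nb_p(s,\chi).
\]

\begin{prop}\label{prop:translate}
{\rm(i)} With $k$ and $m(p)$ in the $i$-th factor of $H$,
\[
\int_{\SL_2(\Z_p)}\rho(km(p))f_s^0\,dk=\Big(\frac xp+\frac{x^{-1}-x/p}{p+1}\,\eta_i\Big)f_s^0 .
\]

{\rm(ii)} For $\eta\in\cH_2$,
\[
M_p(s)(\eta f^0_s)=\frac{\na_p(s,\chi)}{\nb_p(s,\chi)}\,\frac{\beta_p(-s,\bar\chi)}{\beta_p(s,\chi)}\,\eta f^0_{-s}.
\]

{\rm(iii)} If $\chi^2=1$, the representation generated by $f^0_{-1/2}$ does not contain $\cH_2$.
\end{prop}

\begin{proof}
For (i) and (ii) we may absorb $\chi_p$ into $s$. Then
\begin{equation}\label{eq:f0}
f_s^0(g)=\overline{\mu(g)}\,|\mu(g)|^{2s+3},\qquad\mu(g):=J(\omega(g)\varphi^0),
\end{equation}
because the right side is a spherical section with value $1$ at the identity.

Let $U\subset\W(\F_p)$ be isotropic of dimension $r\in\{1,2\}$, and let $K_U$ be its stabilizer in $K_p$. Choose a symplectic basis $u_i,u_i^*$ of $\W(\Z_p)$ such that $u_1^*,\dots,u_r^*$ span $U$, and realize $\omega$ in the corresponding Schr\"odinger model. Let $\mathbf t$ be $m(p)$ in the first $r$ planes and $1$ in the others. Put
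\[
F_U=\int_{K_U}\rho(k\mathbf t)f_s^0\,dk .
\]
The integrand depends only on the lattice $k\mathbf t\W(\Z_p)$; no scalar ambiguity arises, since $\langle\omega(\mathbf t)\varphi^0,\varphi^0\rangle\neq0$. These lattices are represented by $k=n(pB)$, $B\in\Sym_r(\Z/p\Z)$, where $n(B)$ acts as multiplication by $\psi(\sum B_{ii'}y_iy_{i'})$.

Since $F_U$ is $K_U$-invariant, $F_U=F_r(\dim(L\cap U))f_s^0$ for some numbers $F_r(j)$. To find $F_r(j)$, we evaluate $F_U$ at an element $k_j\in K_p$ such that $J\circ\omega(k_j)$ is
\[
\varphi\mapsto\int\varphi(y_1,\dots,y_j,0,\dots,0)\,dy_1\cdots dy_j .
\]
The function $\omega(\mathbf t)\varphi^0$ is $p^{-r/2}$ times the characteristic function of $(p^{-1}\Z_p)^r\times\Z_p^{3-r}$. Hence
\[
\mu(k_jn(pB)\mathbf t)=p^{j-r/2}\,p^{-\mathrm{rk}(B')/2}\gamma(B'),
\]
where $B'$ is the upper left $j\times j$ block of $B$, and $\gamma(B')$ is its Gauss sum normalized to have modulus $1$. With $z=p^{s+2}=p/x$, formula \eqref{eq:f0} gives
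\[
F_r(j)=p^{-j(j+1)/2}\sum_{B'\in\Sym_j(\F_p)}\overline{\gamma(B')}\,z^{2j-r-\mathrm{rk}(B')}.
\]
The sum of $\gamma(B')$ over the matrices of rank one is $0$. For $j=2$, orthogonality of characters gives $\sum_{B'}p^{-\mathrm{rk}(B')/2}\gamma(B')=p$. So the sum of $\gamma(B')$ over rank two is $p(p-1)$. Therefore
\[
F_r(0)=z^{-r},\qquad F_r(1)=p^{-1}z^{2-r},\qquad F_2(2)=p^{-3}\big(z^2+p(p-1)\big).
\]

In particular $F_1(0)=x/p$ and $F_1(1)=1/x$. The left side of (i) is the average of $F_U$ over the $p+1$ lines $U\subset\W_i(\F_p)$. This proves (i).

Let $r=2$. The number of lines in $L\cap U$ is a function in $\cF_1$, with values $0,1,p+1$. So, modulo $\cF_1$, the function $F_2(\dim(L\cap U))$ is $1_{U\subset L}$ times
\[
F_2(2)-(p+1)F_2(1)+pF_2(0)=p^{-3}z^2(1-p^3z^{-2})(1-pz^{-2})=p\,\beta_p(s,\chi).
\]
The operator $M_p(s)$ commutes with right translations and with the projection to $\cH_2$. The projections of the functions $1_{U\subset L}$ span $\cH_2$. Thus (ii) follows from (E1).

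Finally, apply to $f_s^0$ a fixed linear combination of translations, followed by the projection to $\cH_2$. The result is $\eta_sf_s^0$, with $\eta_s\in\cH_2$ entire in $s$. If $\chi^2=1$, then (ii) gives $\beta_p(s,\chi)\eta_{-s}=\beta_p(-s,\chi)\eta_s$. Since $\beta_p(-\frac12,\chi)=0\neq\beta_p(\frac12,\chi)$, we get $\eta_{-1/2}=0$. This proves (iii).
\end{proof}

\subsection{Explicit formula at the unramified primes}
Let $a$ be squarefree. Let $\cW_{a,p}$ be the product of the three normalized spherical Whittaker functions, and $u_i(j)$ the numbers in (W1). For an $H(\F_p)$-invariant function $\eta$ on $\cL$, put
\[
Z_p(s,\eta,a)=\int_{(N_0\bsl H)(\Q_p)}(\eta f_s^0)(h)\,\cW_{a,p}(h)\,dh .
\]
Put $\Lambda_p=\lambda_1(p)+\lambda_2(p)+\lambda_3(p)$ and
\[
\cE_p(s)=1-\frac4{(p+1)(p^2+1)}-\frac{p-1}{p+1}\cdot\frac{\Lambda_px-3(1+p^{-1})x^2}{1-p^{-1}x^2}.
\]
Note that $\cE_p(s)$ does not depend on $a$.

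\begin{thm}\label{thm:local}
For $\Re(s)\geq1$ we have
\begin{equation}\label{eq:sieve}
\sum_{j\geq0}u_1(j)u_2(j)u_3(j)x^j=\cE_p(s)Z_p(s,1,a)+2Z_p(s,\eta^*,a).
\end{equation}
Moreover $Z_p(s,\eta^*,a)\ll p^{-5/2}$, and the integral of $|f^0_s\cW_{a,p}|$ is $1+O(p^{-13/8})$, with absolute constants.
\end{thm}

\begin{proof}
Modulo $N_0$ and $H(\Z_p)$, write
\[
h=\bm(p^j)\big(n(b)m(p^{k_1}),m(p^{k_2}),m(p^{k_3})\big),\qquad\min k_i=0,
\]
and put $|k|=k_1+k_2+k_3$. Then $\mu(h)=p^{-(j+|k|)/2}\mathcal G(b)$, where $\mathcal G(b)=\int_{\Z_p}\psi(by^2)dy$. Also
\[
h^{-1}L_0=\Big\{\sum x_ie_i+y\sum p^{k_i}e_i^*\ \Big|\ \sum p^{k_i}x_i+by=0\Big\}.
\]
So $\eta_{\rm cl}(L(h))=1$ if $|b|>1$ or if two of the $k_i$ are positive. In the other cases, $\eta_i(L(h))=1$ exactly when $k_i>0$. Write $\eta[k]$ for the value of $\eta(L(h))$ when $|b|\leq1$, and $\eta[{\rm cl}]$ for its value when $|b|>1$. By \eqref{eq:f0},
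\begin{equation}\label{eq:Zp}
Z_p(s,\eta,a)=\sum_{j\geq0}\ \sum_{\min k_i=0}x^{j+|k|}\prod_{i=1}^3u_i(j+k_i)\Big(\eta[k]+\eta[{\rm cl}]\sum_{r\geq1}\gamma_r(ap^{2j})x^r\Big),
\end{equation}
where
\[
\gamma_r(a')=p^{-r/2}\int_{|b|=p^r}\overline{\mathcal G(b)}\,\psi(a'b)\,db .
\]
Trivially $|\gamma_r|\leq1$, and $\gamma_1(a')=(\frac{a'}p)p^{-1/2}$.

We have $|x|\leq p^{-2}$ and $u_i(j)\ll p^{j/8}$. The value $\eta^*[k]$ is $O(p^{-3})$, $O(p^{-1})$ or $O(1)$, according as $k$ has $0$, $1$ or $2$ positive entries. The two estimates follow.

By \eqref{eq:Zp}, the left side of \eqref{eq:sieve} is $Z_p(s,\eta_{\rm op},a)$. Integrate Proposition \ref{prop:translate}(i) against $\cW_{a,p}$, and move the Hecke operator to $\cW_{a,p}$, on which it acts by $\lambda_i(p)/(p+1)$. We obtain
\[
Z_p(s,\eta_i,a)=\frac{\lambda_i(p)x-(1+p^{-1})x^2}{1-p^{-1}x^2}\,Z_p(s,1,a).
\]
Now \eqref{eq:sieve} follows from \eqref{eq:open}.
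\end{proof}

For $\Re(s)\geq\frac14$ we have $\cE_p(s)=1+O(p^{-9/8})$. If $\chi^2=1$, then
\begin{equation}\label{eq:Ehalf}
\cE_p(\tfrac12)=\frac{(1+p^{-1})(1+p^{-1}+p^{-2})-\chi_p(p)\Lambda_pp^{-3/2}}{(1+p^{-1})^2(1+p^{-2})}.
\end{equation}
This is positive, since $|\Lambda_p|<3(p^{1/2}+p^{-1/2})$ and $1+p^{-1}+p^{-2}\geq3p^{-1}$.

\section{The triple Dirichlet series}\label{sec:global}

\subsection{Global zeta integral and Dirichlet series}
For $\phi\in\sigma_S$ and $a\in\Q^\times$, let $W_a(h)$ be the Fourier coefficient of $\phi$ for the character $\psi(a(b_1+b_2+b_3))$. Then
\[
\int_{[N_0]}\phi(nh)\,dn=\sum_{a\in\Q^\times}W_a(h),\qquad W_{at^2}(h)=W_a(\bm(t)h)\quad(t\in\Q^\times).
\]
Let $a=a_\delta t_a^2$ be squarefree, with $t_a\in\Q_S^\times$. By uniqueness of Whittaker models,
\begin{equation}\label{eq:Wa}
W_a(h)=A(a)|a|_S^{-3/2}\chi(t_a)\cW_{\phi,\delta}(\bm(t_a)h_S)\prod_{p\notin S}\cW_{a,p}(h_p),
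\end{equation}
with $A(a)$ independent of $\phi$. By (W2) and H\"older's inequality,
\[
\sum_{|a|\leq X}|A(a)|\ll X^{1+\ep}.
\]

Let $\ell$ be a squarefree positive integer prime to $S$. With $a$ running over the squarefree integers in $\delta$, and $p$ over the primes outside $S$, put
\begin{align*}
D_\delta(s)&=\sum_a\frac{A(a)}{|a|_S^{(s+1)/2}}\prod_p\ \sum_{j\geq0}u_1(j)u_2(j)u_3(j)x^j,\\
\xi_\delta(s,\chi,\ell)&=\sum_a\frac{A(a)}{|a|_S^{(s+1)/2}}\prod_{p\mid\ell}Z_p(s,\eta^*,a)\prod_{p\nmid\ell}Z_p(s,1,a).
\end{align*}
By Theorem \ref{thm:local} these series converge absolutely for $\Re(s)>1$, and
\begin{gather}
\xi_\delta(s,\chi,\ell)\ll\ell^{-5/2+\ep}\qquad(\Re(s)\geq1+\ep),\label{eq:trivial}\\
D_\delta(s)=\sum_\ell\xi_\delta(s,\chi,\ell)\prod_{p\mid\ell}2\prod_{p\nmid\ell}\cE_p(s)\qquad(\Re(s)>1).\label{eq:expansion}
\end{gather}

The series $D_\delta$ are the ones we want to study. Indeed, put
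\[
\cM(s,\phi)=\int_{\Q^\times\bsl\A^\times}\sum_{a\in\Q^\times}W_a(\bm(t))\chi(t)|t|^{s-2}d^\times t .
\]
Every non-zero rational number is $at^2$ with $a$ squarefree, for exactly two $t\in\Q^\times$. So \eqref{eq:Wa} gives
\begin{equation}\label{eq:mellin}
\cM(s,\phi)=\tfrac12\sum_\delta\cM_\delta(s,\phi)D_\delta(s).
\end{equation}

The series $\xi_\delta$ are the ones that Garrett's integral produces. For a standard section $f_s$ of $I_S(s,\chi)$, put
\[
f_{s,\ell}=f_s\otimes\bigotimes_{p\mid\ell}\eta^*f_s^0\otimes\bigotimes_{p\nmid\ell}f^0_s,\qquad Z(s,f,\phi,\ell)=\int_{[H]}E(h,f_{s,\ell})\phi(h)\,dh .
\]

\begin{prop}\label{prop:unfold}
The functions $\xi_\delta(s,\chi,\ell)$ continue meromorphically to $\Re(s)>-\frac12$, and
\begin{equation}\label{eq:unfold}
Z(s,f,\phi,\ell)=\tfrac12\sum_\delta Z_\delta(s,f_s,\phi)\,\xi_\delta(s,\chi,\ell).
\end{equation}
In $\Re(s)\geq0$ they are holomorphic except for at most a simple pole at $s=\frac12$.
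\end{prop}

\begin{proof}
Let $\Re(s)>2$, and split the Eisenstein series according to the $H(\Q)$-orbits of Lagrangians $L$. Suppose that $L\cap\W_i\neq0$. The transvections along this line form a normal subgroup of the stabilizer of $L$ in $H$. They leave the corresponding term of the Eisenstein series invariant. So this orbit contributes $0$, because $\sigma_i$ is cuspidal.

By Lemma \ref{lem:orbit}, what remains is
\[
\int_{H_0(\Q)\bsl H(\A)}f_{s,\ell}(h)\phi(h)\,dh=\frac12\sum_{a\ \rm squarefree}\int_{N_0(\A)\bsl H(\A)}f_{s,\ell}(h)W_a(h)\,dh .
\]
The right side converges absolutely by Lemma \ref{lem:bad}(i) and Theorem \ref{thm:local}. Insert \eqref{eq:Wa} and replace $h_S$ by $\bm(t_a)^{-1}h_S$. This produces the factor $\chi(t_a)^{-1}|t_a|_S^{2-s}$ and proves \eqref{eq:unfold}. The other assertions follow from (E1), (E2), Lemma \ref{lem:bad}(iii) and the absolute convergence for $\Re(s)>1$.
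\end{proof}

\subsection{Functional equation and convexity bound}

\begin{prop}\label{prop:convex}
There is a constant $B$ such that, for $\frac14\leq\Re(s)\leq1+\ep$,
\[
(s-\tfrac12)\,\xi_\delta(s,\chi,\ell)\ll\ell^{-2\Re(s)-1/2+O(\ep)}(1+|s|)^B .
\]
\end{prop}

\begin{proof}
Put
\[
\Xi_\delta(s,\chi,\ell)=\nb^S(s,\chi)\prod_{p\mid\ell}\beta_p(s,\chi)\cdot\xi_\delta(s,\chi,\ell).
\]
For $\Re(s)\geq\frac14$ we have $|\Xi_\delta|\asymp\ell^{2\Re(s)}|\xi_\delta|$. By \eqref{eq:unfold}, (E1), Lemma \ref{lem:H2} and Proposition \ref{prop:translate}(ii), for $|\Re(s)|<\frac12$,
\[
\sum_\delta Z_\delta(s,f_s,\phi)\Xi_\delta(s,\chi,\ell)=\frac{\na^S(s,\chi)}{\nb^S(-s,\bar\chi)}\sum_\delta Z_\delta(-s,M_S(s)f_s,\phi)\Xi_\delta(-s,\bar\chi,\ell).
\]
For fixed $s$ outside a discrete set, both sides are continuous in $f_s$. So the identity holds for smooth sections. With the data of Lemma \ref{lem:bad}(ii), it becomes
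\begin{equation}\label{eq:FE}
\Xi_{\delta_0}(s,\chi,\ell)=\sum_\delta\Gamma_{\delta_0,\delta}(s)\,\Xi_\delta(-s,\bar\chi,\ell).
\end{equation}
Here $\Gamma_{\delta_0,\delta}$ is meromorphic in $\Re(s)<\frac12$ and \emph{does not depend on $\ell$}. This continues $\Xi_{\delta_0}$ to $\C$.

We next bound $\Gamma_{\delta_0,\delta}$. The quotient $\na^S(s,\chi)/\nb^S(-s,\bar\chi)$ is a product of Tate gamma factors at the places in $S$. At a finite place, $M_v(s)$ is rational in $p^{-s}$ on the sections of a fixed level. At the real place, a polynomial multiple of $M_\infty(s)$ is an absolutely convergent intertwining integral composed with a differential operator which is polynomial in $s$ \cite{VW}. Hence there is a function $R(s)\not\equiv0$, independent of $\ell$, with the following properties. It is a product of a polynomial in $s$ and of polynomials in $p^{-s}$, $p\in S$. The functions $R\Gamma_{\delta_0,\delta}$ have polynomial growth in $-2\leq\Re(s)\leq0$. The functions $R\Xi_\delta$ are holomorphic in $\Re(s)\geq-2$.

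Now \eqref{eq:trivial} and \eqref{eq:FE} give
\begin{equation}\label{eq:lines}
R(s)\Xi_\delta(s,\chi,\ell)\ll\ell^{-1/2+O(\ep)}(1+|s|)^B
\end{equation}
on the two lines $\Re(s)=\pm(1+2\ep)$.

To interpolate, we need a bound for fixed $\ell$. Apply Cramer's rule to \eqref{eq:unfold}, using Lemmas \ref{lem:tame} and \ref{lem:bad}. It shows that $R\Xi_\delta$ is a quotient of two bounded holomorphic functions on the strip $-\frac14<\Re(s)<4$. Since $R\Xi_\delta$ is holomorphic there, $\log^+|R\Xi_\delta|$ has a harmonic majorant. By Harnack's inequality,
\[
\log^+|R(s)\Xi_\delta(s,\chi,\ell)|\ll_\ell e^{\pi|\Im s|/4}\qquad(0\leq\Re(s)\leq2).
\]
The same holds for $\bar\chi$. After enlarging $R$, it extends to $|\Re(s)|\leq2$ by \eqref{eq:FE}.

The two lines are less than $4$ apart. So the Phragm\'en--Lindel\"of theorem gives \eqref{eq:lines} between them. Finally, $(s-\frac12)\Xi_\delta$ is holomorphic in $\Re(s)>0$. We may therefore divide by $R$, using the maximum principle near its zeros.
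\end{proof}

\subsection{The principal part at $s=\frac12$}
Let $\chi^2=1$ and $\chi_V=\chi$. For a cusp form $\phi\in\sigma$ put
\[
\theta(\phi,\varphi)(r)=\int_{[H]}\overline{\theta(h,r;\varphi)}\,\phi(h)\,dh\qquad(r\in\OO(V)(\A)).
\]
For pure tensors this is a product of theta lifts of vectors in $\sigma_1,\sigma_2,\sigma_3$. It is rapidly decreasing by (W3). Since $\mathfrak z$ fixes the constants, Fubini's theorem gives
\begin{equation}\label{eq:seesaw}
\int_{[H]}\overline{\Theta(h,\varphi)}\,\phi(h)\,dh=\int_{[\OO(V)]}\theta(\phi,\mathfrak z\varphi)(r)\,dr=\int_{[\OO(V)]}\theta(\phi,\varphi)(r)\,dr .
\end{equation}

\begin{lem}\label{lem:nopole}
If $\ell>1$, then $\xi_\delta(s,\chi,\ell)$ is holomorphic at $s=\frac12$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:bad}(iii), it suffices to show that $Z(s,f,\phi,\ell)$ has no pole. We may assume $\chi^2=1$. Let $p\mid\ell$, and consider the component in $\overline{\Theta(V)}$ of the residue of $E(g,f_{s,\ell})$.

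Suppose that $V_p$ is anisotropic. The unramified representation $\pi_{1,p}\otimes\chi_p$ has no transfer to $\SO(V_p)$. So \eqref{eq:seesaw} vanishes by (W3).

Suppose that $V_p$ is isotropic. Since $\chi_p$ is unramified, $V_p$ has a self-dual lattice. So the irreducible representation $\overline{R(V_p)}$ is generated by $f^0_{-1/2}$. By Proposition \ref{prop:translate}(iii) it does not contain $\cH_2$. The section $f_{s,\ell}$ has $K_p$-type $\cH_2$, so the component is zero.
\end{proof}

\begin{thm}\label{thm:global}
The function $(s-\frac12)D_\delta(s)$ extends holomorphically to $\Re(s)>\frac14$, with polynomial growth in vertical strips. Moreover
\[
\Res_{s=1/2}D_\delta(s)=\prod_{p\notin S}\cE_p(\tfrac12)\cdot\Res_{s=1/2}\xi_\delta(s,\chi,1).
\]
Some $D_\delta$ has a pole at $s=\frac12$ if and only if some $Z(s,f,\phi,1)$ has one.
\end{thm}

\begin{proof}
The products $\prod_{p\nmid\ell}\cE_p(s)$ are holomorphic and uniformly bounded for $\Re(s)\geq\frac14$. By Proposition \ref{prop:convex} and \eqref{eq:trivial}, the series \eqref{eq:expansion}, multiplied by $s-\frac12$, converges locally uniformly when $2\Re(s)+\frac12>1$. Its sum has polynomial growth. By Lemma \ref{lem:nopole} only $\ell=1$ contributes to the residue. The last assertion follows from \eqref{eq:Ehalf}, \eqref{eq:unfold} and Lemma \ref{lem:bad}(iii).
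\end{proof}

\subsection{Proofs of Theorems \ref{thm:main} and \ref{thm:crit}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $S$ consist of $\infty$ and the primes dividing the levels. By linearity we may assume that $g_i$ corresponds to a pure tensor $\phi_i$ in some $\sigma_i$. Put $\phi=\phi_1\otimes\phi_2\otimes\phi_3$. The group $\bm(\widehat\Z^\times)$ acts on $\phi$ by $\chi^{-1}$, where $\chi$ is the idele class character attached to $\chi_{g_1}\chi_{g_2}\chi_{g_3}$. So \eqref{eq:central} holds at the finite places. It then holds at $\infty$, because $\bm(-1)\in H(\Q)$ acts trivially.

The terms of $\cM(s,\phi)$ with $\pm a>0$ give $D_\pm(\frac{s+1}2)$ times the Mellin transform of a product of three archimedean Whittaker functions. The same Mellin transform divides the terms of \eqref{eq:mellin} with $\delta_\infty=\pm$. Cancelling it, we get
\begin{equation}\label{eq:classical}
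D_\pm\Big(\frac{s+1}2\Big)=\sum_{\delta_\infty=\pm}\kappa_\delta\,q_\delta^{\,s}\,D_\delta(s)\prod_{p\in S}\cM_{\delta,p}(s,\phi_p),
\end{equation}
with constants $\kappa_\delta\neq0$ and $q_\delta>0$. Here $\cM_{\delta,p}$ is the factor of $\cM_\delta$ at the finite place $p$. By (W1) it is holomorphic and bounded in vertical strips in $\Re(s)\geq0$. The first assertion now follows from Theorem \ref{thm:global} with $w=(s+1)/2$. The asymptotic formula follows by Mellin inversion, moving the contour to $\Re(w)=\frac58+\ep$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:crit}]
Let $\chi^2=1$. We first show that (b) holds if and only if \eqref{eq:seesaw} is non-zero for some $V$ with $\chi_V=\chi$, some $\sigma_i$ with Shimura lifts $\pi_i$, and some $\phi$ and $\varphi$.

The integral over $[\OO(V)]$ is non-zero for some vectors exactly when three conditions hold: the three theta lifts are non-zero, their trilinear period over $[\SO(V)]$ is non-zero, and each $-1\in\OO(V_v)$ acts trivially on their product. By (W3), the first condition can be met if and only if the $\pi_i\otimes\chi$ transfer to $B$ and $\prod_iL(\frac12,\pi_i\otimes\chi)\neq0$. By (W4), the second can be met if and only if $L(\frac12,\pi_1\times\pi_2\times\pi_3\otimes\chi)\neq0$, and then $\varepsilon(B_v)$ is the local root number of this triple product. In that case $-1\in\OO(V_v)$ acts by
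\[
\varepsilon(B_v)^3\prod_{i=1}^3\varepsilon_v(\tfrac12,\pi_i\otimes\chi)=\varepsilon_v(\tfrac12,\Pi\otimes\chi).
\]
This proves the claim.

Assume (a). By \eqref{eq:classical} and Theorem \ref{thm:global}, some $Z(s,f,\phi,1)$ has a pole at $\frac12$. By (E2), we have $\chi^2=1$ and some integral \eqref{eq:seesaw} is non-zero. So (b) holds.

Assume (b). By (E2), some integral $\int_{[H]}E(h,f_s)\phi(h)dh$ has a pole at $\frac12$. Since $\bm(-1)$ is central at each place, this forces \eqref{eq:central}. Take $S$ so large that all data are spherical outside $S$. By Theorem \ref{thm:global}, some $D_\delta$ has a pole.

It remains to choose classical vectors. Let $p\in S$. By convolution along $n(\Q_p)$, we can make $t\mapsto\cW_{\phi_{i,p},\delta_p}(m(t))$ any function in $C_c^\infty(\Q_p^\times)$ with the parity of $\sigma_{i,p}$, and make the corresponding functions for the other classes zero. Take these functions to be characters $\chi_{i,p}^{-1}$ restricted to $p^j\Z_p^\times$, with $j$ large and $\chi_{1,p}\chi_{2,p}\chi_{3,p}=\chi_p$. This is possible by \eqref{eq:central}. Averaging $\phi_{i,p}$ over $n(\Z_p)$, and over $m(\Z_p^\times)$ against $\chi_{i,p}$, does not change these functions. At $\infty$ take non-zero weight vectors. The resulting $\phi_i$ are classical forms on some $\Gamma_0(4M)$, and the triple has type $(\pi_1,\pi_2,\pi_3;\chi)$. For the sign $\delta_\infty$, the right side of \eqref{eq:classical} is $D_\delta(s)$ times a non-zero exponential function. So (a) holds.
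\end{proof}

\section{Application to sums of three squares}\label{sec:appl}

Let $V=\Q^3$ with the form $|y|^2$, let $\chi=\chi_V=\chi_{-1}$, and let $S=\{2,\infty\}$. The group $\OO(V_S)$ is compact and preserves $\Z_2^3$. The lattice $\Z^3$ has class number one, and $\OO_3(\Z[\frac12])=\OO_3(\Z)$ has order $48$. For a Schwartz function $\varphi$ on $V_S$ or $V_S^3$, let $\theta(\varphi)$ be the theta series obtained by using the characteristic function of the integral vectors outside $S$.

For $Y$ as in Theorem \ref{thm:sphere}, put $\varphi_Y=Y(y)e^{-2\pi|y|^2}\otimes1_{\Z_2^3}$. Then $\theta(\varphi_Y)$ is a holomorphic cusp form of weight $\deg Y+\frac32$, with $c(n)=n^{-1/4}r(n,Y)$. If it is non-zero, its Shimura lift satisfies $\chi_p(p)\lambda(p)=\lambda_Y(p)$.

We use Rallis' inner product formula \cite[\S2]{Qiu}, \cite{Ya}. Let $\tau$ be the automorphic representation of $\SO(V)$ attached to $Y$. For $u,u'\in\tau$ spherical outside $S$, write $\theta(u,\varphi)$ for the theta lift of $u$. Give $\SO(V_S)$ and each $\SO_3(\Z_p)$ volume $1$. Our measure on $\SL_2(\A)$ is $\zeta^S(2)$ times the Tamagawa measure, so the formula reads
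\[
\langle\theta(u,\varphi),\theta(u',\varphi')\rangle=L^{(2)}(\tfrac12,Y)\int_{\SO(V_S)}\langle\omega_V(r)\varphi,\varphi'\rangle\langle\tau(r)u,u'\rangle\,dr .
\]
Here $[\SO(V)]$ has volume $1/24$. Take $u(r)=\langle\varphi_Y,\omega_V(r)\varphi_Y\rangle$ and let $u'$ vary. By (W3) the lift of $\theta(\varphi_Y)$ back to $\SO(V)$ lies in $\tau$. So Schur orthogonality gives
\begin{equation}\label{eq:rallis}
\langle\theta(\varphi_Y),\theta(\varphi')\rangle=24\,L^{(2)}(\tfrac12,Y)\,\langle\varphi_Y,\varphi'\rangle\qquad(\varphi'\in\cS(V_S)).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:sphere}]
If some $\theta(\varphi_{Y_i})$ vanishes, then the sum is $0$, and $\mathcal K=0$ by \eqref{eq:rallis}. So assume that none vanishes. Put $\varphi=\otimes_i\varphi_{Y_i}$, $\phi=\otimes_i\theta(\varphi_{Y_i})$ and $\mathbf L=\prod_iL^{(2)}(\frac12,Y_i)$. By Theorem \ref{thm:main}, we only have to compute a residue.

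Let $f_s$ be a standard section of $I_S(s,\chi)$, and put $f=f_{1/2}$. By (E2) and class number one, the component in $\overline{\Theta(V)}$ of the residue of $E(g,f_{s,1})$ is $\overline{\theta(\varphi_f)}$, for a unique $\OO(V_S)$-invariant $\varphi_f\in\cS(V_S^3)$. The other components pair to zero with $\phi$, by (W3) and \eqref{eq:seesaw}. Hence \eqref{eq:unfold} and \eqref{eq:rallis} give
\begin{equation}\label{eq:res1}
\int_{(H_0\bsl H)(\Q_S)}f(h)\,\mathcal R(\sigma(h)\phi)\,dh=24^3\,\mathbf L\,\langle\varphi,\varphi_f\rangle,
\end{equation}
where
\[
\mathcal R(\phi)=\tfrac12\sum_\delta\cM_\delta(\tfrac12,\phi)\Res_{s=1/2}\xi_\delta(s,\chi,1).
\]

We determine $\varphi_f$ from a Fourier coefficient. Let $n(B)$, $B\in\Sym_3$, and $m(y)$, $y\in\GL_3$, be the usual elements of the stabilizer of $\langle e_1,e_2,e_3\rangle$. Choose $\gamma\in G(\Z)$ with $\gamma^{-1}L_0=\langle e_1^*,e_2^*,e_3^*\rangle$. For a non-singular symmetric matrix $T$ put
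\[
\mathcal J_T(f_s)=\int_{\Sym_3(\Q_S)}f_s(\gamma n(B))\psi(\mathrm{tr}\,TB)\,dB .
\]
This continues to an entire family of continuous functionals \cite{Ka,Wal}. For $T=1_3$ and $p\notin S$, the corresponding integral of $f^0_s$ is $\zeta_p(s+\frac12)/\nb_p(s,\chi)$ \cite{Sh}. So the Fourier coefficient of $E(g,f_{s,1})$ at $T=1_3$ and $g\in\tilde G_S$ is
\[
\frac{\zeta^S(s+\frac12)}{\zeta^S(2s+1)\zeta^S(2s+3)}\,\mathcal J_{1_3}(\rho(g)f_s).
\]
The residue of $\zeta^S$ at $1$ is $\frac12$. The only ternary space which represents $1_3$ is $V$, and it has $48$ representations integral outside $2$. We compare coefficients at $g=m(y)$, $y\in\GL_3(\Q_S)\subset V_S^3$, and cancel $\chi(\det y)|\det y|_S^{3/2}$ on both sides. This gives
\begin{equation}\label{eq:phif}
\overline{\varphi_f(y)}=\kappa\,\mathcal J_{{}^tyy}(f),\qquad\kappa=\frac1{96\,\zeta^S(2)\zeta^S(4)}.
\end{equation}

By the Casselman--Wallach theorem, $f\mapsto\varphi_f$ extends continuously to smooth vectors. So \eqref{eq:res1} and \eqref{eq:phif} hold for all smooth $f$. Take $f$ with compact support modulo $P$ in the intersection of the open $H$-orbit and the cell $P\gamma\,n(\Sym_3)$. By \eqref{eq:phif},
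\[
\langle\varphi,\varphi_f\rangle=\kappa\int_{\Sym_3(\Q_S)}f(\gamma n(B))f_\varphi(\gamma n(B))\,dB=\kappa\int_{(H_0\bsl H)(\Q_S)}f(h)f_\varphi(h)\,dh .
\]
For the second equality, note that $ff_\varphi$ is a density on $P\bsl G$, which we integrate in two charts. Both charts are open immersions over $\Z[\frac12]$. So their gauge forms differ by a unit of $\Z[\frac12]$, which has $|\cdot|_S=1$.

Comparing with \eqref{eq:res1}, we find $\mathcal R(\sigma(h)\phi)=24^3\kappa\mathbf Lf_\varphi(h)$ on a dense set of $h$. By continuity this holds at $h=1$. Put $d=\sum_i\deg Y_i$. By \eqref{eq:mellin} and Theorem \ref{thm:global},
\[
\Res_{s=1/2}\cM(s,\phi)=24^3\kappa\,\mathbf L\prod_{p>2}\cE_p(\tfrac12)\int_{S^2}Y_1Y_2Y_3\cdot\int_0^\infty t^{d+3}e^{-6\pi t^2}\frac{dt}t,
\]
where $S^2$ carries the surface measure. On the other hand, $\Z_2^\times$ has volume $\frac12$, so the definition of $\cM$ gives
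\[
\cM(s,\phi)=\frac12\sum_{n\geq1}\frac{\prod_ir(n,Y_i)}{n^{s/2+5/4}}\int_0^\infty t^{d+s+5/2}e^{-6\pi t^2}\frac{dt}t .
\]
Hence the residue of $\sum_n\prod_ir(n,Y_i)\,n^{-w}$ at $w=\frac32$ is $\frac12\mathcal K'\int_{S^2}Y_1Y_2Y_3$, where
\[
\mathcal K'=2\cdot24^3\kappa\,\mathbf L\prod_{p>2}\cE_p(\tfrac12)=288\,\mathbf L\prod_{p>2}(1-p^{-2})(1-p^{-4})\cE_p(\tfrac12).
\]
By \eqref{eq:Ehalf}, $\mathcal K'=\mathcal K$. In polar coordinates, the integral in Theorem \ref{thm:sphere} is $\frac12\tilde\Psi(\frac32)X^{3/2}\int_{S^2}Y_1Y_2Y_3$. This gives the main term. The error term is that of Theorem \ref{thm:main}, multiplied by $X^{3/4}$.
\end{proof}

\end{document}
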